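\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\E{\mathbb E}\def\P{\mathbb P}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\eps{\varepsilon}\def\1{\mathbf 1}
\def\CE{\mathcal E}\def\CS{\mathcal S}\def\CU{\mathcal U}\def\CG{\mathcal G}

\begin{document}
\title{The Larkin law for the pinning threshold of an elastic interface in dimensions two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the pinning threshold of $\partial_tu=\Delta u+hf_x(u)+F$ on $\Z^d$, $d=2,3$, equals $(\Lambda+o(1))h^{4/(4-d)}$ as $h\to0$. The constant $\Lambda$ depends on the smooth stationary random force $f$ only through its covariance, and is positive unless the covariance is constant. The proof combines a priori bounds for all equilibria, uniform in the singular continuum limit, with an inequality that replaces the disorder in a box by a random force independent of the height.
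\end{abstract}

\tableofcontents

\section{Introduction}
Our goal is to find the weak disorder asymptotics of the pinning threshold for the quenched Edwards--Wilkinson equation
\begin{equation}\label{eq:QEW}
\partial_tu(t,x)=\Delta u(t,x)+hf_x(u(t,x))+F,\qquad x\in\Z^d,\quad d\in\{2,3\}.
\end{equation}
Here $h\in(0,1]$, and the $f_x$ are independent copies of a centred stationary process $f:\R\to\R$ with smooth paths and $\E|f^{(j)}(0)|^p<\infty$ for all $j,p$. We write $R(a)=\E f(0)f(a)$. An \emph{equilibrium} is a function of $x$ for which the right side of \eqref{eq:QEW} vanishes, and a \emph{supersolution} is one for which it is nonpositive. A nonnegative supersolution blocks the interface started at zero, and the pinning threshold is
\[
F_c(h)=\sup\{F:\text{almost surely there is a supersolution }u:\Z^d\to[0,\infty)\}.
\]
The theory of collective pinning, due to Larkin and Ovchinnikov \cite{LO} for vortex lattices and to Lee and Rice \cite{LR} for charge density waves, predicts that $F_c(h)$ is proportional to $h^{4/(4-d)}$. See \cite{LNST} for interfaces. The prediction comes from balancing elasticity against disorder at the Larkin length $h^{-2/(4-d)}$, where perturbation theory breaks down. The closest earlier work consists of
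\begin{enumerate}
\item pinning by obstacles of one sign \cite{DDS}, and by a medium of mean zero for one-dimensional interfaces \cite{DJS};
\item criteria for positive speed \cite{BT,DS};
\item the order of the threshold for curves among dilute strong obstacles \cite{CDO,FI};
\item a non-rigorous perturbative computation of the weak disorder prefactor, in terms of the covariance, for a line with long-range elasticity \cite{DLR}, where the short-range case is left open.
\end{enumerate}
None of these gives the asymptotics of $F_c(h)$. Our main result is the following.

\begin{theorem}\label{thm:main}
For $d\in\{2,3\}$ the limit
\[
\Lambda_d(R)=\lim_{h\to0}h^{-4/(4-d)}F_c(h)
\]
exists, is finite, and depends on the law of $f$ only through $R$. If $R$ is not constant, then $\Lambda_d(R)>0$.
\end{theorem}

\begin{remark}
No Gaussianity, symmetry or mixing of $f$ is assumed, so random bond, random field and periodic media are all covered. The Fukuyama--Lee--Rice model with impurity concentration $c$ has $f(a)=\eta\sin(a-\beta)$, with $\beta$ a uniform phase and $\eta$ an independent Bernoulli$(c)$ variable. The theorem gives $F_c\sim\Lambda_d(\frac12\cos)\,(ch^2)^{2/(4-d)}$, which is the Lee--Rice law. We obtain no closed formula for $\Lambda_d(R)$.
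\end{remark}

To describe the proof we measure distances in Larkin lengths. Put $\alpha=2-d/2$, $\eps^{-1}=\lceil h^{-1/\alpha}\rceil$ and $\kappa=h\eps^{-\alpha}$, so that $\kappa\in[1,2]$ and $\kappa\to1$ as $h\to0$. After rescaling $F$ by $\eps^{-2}$, equilibria solve
\begin{equation}\label{eq:static}
\Delta u+\xi(u)+F=0\quad\text{on }\eps\Z^d,\qquad \xi_x=\kappa\eps^{-d/2}f_{x/\eps},
\end{equation}
where $\Delta$ is now the Laplacian of mesh $\eps$ and $\xi(u)(x)=\xi_x(u(x))$. We must show that $\Lambda^h=\eps^{-2}F_c(h)$ converges. As $\eps\to0$, \eqref{eq:static} becomes a singular equation of generalized parabolic Anderson type, driven by spatial white noise. Its basic property is the statistical tilt symmetry \cite{SVBO}: for every deterministic function $\phi$,
\begin{equation}\label{eq:tilt}
\xi^\phi\overset{\rm law}=\xi,\qquad\text{where }\xi^\phi_x=\xi_x(\cdot+\phi(x)).
\end{equation}

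For $L\in20\mathbb N$ let $\T_L=\eps\Z^d/L\Z^d$, with independent disorder at its sites. Let $\CE_L(F,A)$ be the event that \eqref{eq:static} has a solution on $\T_L$ with $|u|\le AL^2$, and $\CE_L^+(F,A)$ the event that it has such a supersolution. The first step is universality in finite volume.

\begin{proposition}\label{prop:transfer}
Let $\P_n$ and $\tilde\P_n$ correspond to $(f,h_n)$ and $(\tilde f,\tilde h_n)$, where $h_n,\tilde h_n\to0$ and $f,\tilde f$ have the same covariance. For all $L,A,F$ and $\delta>0$,
\[
\limsup_n\big(\P_n(\CE_L(F,A))-\tilde\P_n(\CE^+_L(F-\delta,A+1))\big)\le0.
\]
\end{proposition}

The second step shows that large tori detect the threshold, uniformly in the mesh.

\begin{proposition}\label{prop:sharp}
For every sequence $h_n\to0$ there are a subsequence and a number $\Lambda\in[0,\infty)$ such that, along the subsequence:
\begin{enumerate}
\item $\Lambda^{h_n}\to\Lambda$;
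\item if $0<F<\Lambda$, then $\lim_L\liminf_n\P_n(\CE_L(F,A))=1$ for some $A$;
\item if $F>\Lambda$, then $\lim_L\limsup_n\P_n(\CE^+_L(F,A))=0$ for every $A$.
\end{enumerate}
\end{proposition}

It is then enough to prove positivity for one law with a given covariance.

\begin{proposition}\label{prop:positive}
If $f$ is Gaussian and $R$ is not constant, then $\liminf_{h\to0}\Lambda^h>0$.
\end{proposition}

\begin{remark}
Below the Larkin length we use effective forces, as in the renormalization group approach to singular equations \cite{Ku,Du,CF}. Esquivel and Schwarzfischer \cite{ES} make a local estimate uniform in a large constant by absorbing the constant into the nonlinearity. We do this with quadratic polynomials, at the price of a union bound. Union bounds over slopes are used for ground states of a line in \cite{OPW}. Testing an effective force with paraboloids is standard in stochastic homogenization \cite{CSW}.
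\end{remark}

\section{Proof of the main theorem}
Constants may depend on $d$ and on the law of $f$, but not on $h$ unless $h$ has been fixed. We write $\langle\zeta,\psi\rangle=\eps^d\sum\zeta\psi$, $\|\psi\|_2^2=\langle\psi,\psi\rangle$, $Q_\ell(x)=x+[-\ell,\ell)^d$ and $Q_\ell=Q_\ell(0)$. The lengths $\ell,L$ are integers. The letter $r$ denotes a power of two with $r\ge r_0$, where $r_0$ is the power of two in $(\eps/2,\eps]$. A \emph{quadratic} is a polynomial of degree at most two.

We use the comparison principle in two forms. The minimum of two supersolutions is a supersolution. On a finite set, there is a solution between any subsolution and any supersolution above it.

With $\nabla$ denoting difference quotients, set
\begin{gather*}
|v|_r=\max_{j\le4}r^j\|\nabla^jv\|_\infty,\qquad
\|\zeta\|_r=\sup_x\sup\{r^{-d}|\langle\zeta,\psi\rangle|:\ |\psi|_r\le1,\ \operatorname{supp}\psi\subset Q_r(x)\},\\
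[\zeta]_\ell=\sum_{r\le\ell}(r/\ell)^2\|\zeta\|_r.
\end{gather*}
A norm taken \emph{on $U$} has its base point restricted to $U$. In a local inequality at scale $r$, the right side is taken on the $Cr$-neighbourhood of the set used on the left. A partition of unity gives $\|\zeta\|_{r'}\le C\|\zeta\|_r$ for $r'\ge r/2$, and $[\zeta]_L\le C[\zeta]_\ell$ for $L\ge\ell$.

Appendix \ref{app} provides convolution operators $P_r,\Gamma_r$ of range $Cr$. They satisfy $P_{r_0}=I$ and, with $G_r=\sum_{r'<r}\Gamma_{r'}$,
\begin{equation}\label{eq:kernels}
P_r-P_{2r}=-\Delta\Gamma_r,\quad I=P_r-\Delta G_r,\quad
|P_r\zeta|_r\le C\|\zeta\|_r,\quad |\Gamma_r\zeta|_r\le Cr^2\|\zeta\|_r.
\end{equation}

Multiplying by a cutoff and summing by parts, we can expand a function $v$ on a cube of side $Cr$ in deterministic sines and cosines:
\begin{equation}\label{eq:fourier}
v=\sum_\nu c_\nu e_\nu,\qquad |c_\nu|\le C\omega_\nu\operatorname{avg}\sum_{j\le4}r^j|\nabla^jv|,\qquad\omega_\nu=(1+|\nu|)^{-4}.
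\end{equation}
The average is over a larger cube, and $\sum\omega_\nu<\infty$ since $d\le3$. Expanding test functions in this way gives, for random $\zeta$,
\begin{equation}\label{eq:sup}
\|\langle\zeta,\psi\rangle\|_{L^p}\le\|\psi\|_2\ \text{ for all }\psi
\quad\Longrightarrow\quad
\big\|\,\|\zeta\|_r\text{ on }Q_r(x)\,\big\|_{L^p}\le Cr^{-d/2}.
\end{equation}

\subsection{Equilibria below the Larkin length}
For a family $b=(b_x)$ of smooth functions, solve $\zeta=b(G_r\zeta)$ as a formal power series in the variables $b_x^{(j)}(0)$. Let $\Pi^k_r(b)$ be the part of degree $k$. Define
\[
\Pi_r[\phi]=\sum_{k=1}^8\Pi_r^k(\xi^\phi),\qquad
H_r(\phi,y)=\Pi_r\big[\phi+\Gamma_r\Pi_{2r}[\phi]+y\big]-\Pi_{2r}[\phi].
\]
In particular $\Pi_{r_0}[\phi]=\xi(\phi)$. Lemma \ref{lem:pathwise} bounds these maps near $x$ when a random variable $\Xi_{r,x}(\xi)$, which has uniformly bounded moments, is at most $r^{-1/4}$.

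Let $U$ be $Q_{5\ell}$ or $\T_\ell$, and let $K\ge1$. For each $r\le r_*$ fix an $r$-net of points $x\in U$. For each such point fix a $1$-net of the harmonic quadratics bounded by $CK$ on $Q_{Cr}(x)$; it has at most $CK^9$ elements. Let $\CG(K,r_*)$ be the event that $\Xi_{r,x}(\xi^q)\le r^{-1/4}$ for all these $r,x,q$. By \eqref{eq:tilt} and Markov's inequality,
\begin{equation}\label{eq:good}
\P(\CG(K,r_*)^c)\le C_p\,\ell^3K^9r_*^p\qquad\text{for every }p.
\end{equation}
On this event Lemma \ref{lem:pathwise}, applied to $\xi^q$ and $\phi-q$, covers every $\phi$ that is locally at bounded $|\cdot|_r$-distance from a quadratic of the net.

\begin{lemma}\label{lem:apriori}
There is $c>0$ with the following property. Let $r_0\le r_*\le c$ and assume $\CG(K,r_*)$. Suppose that on $U$
\[
|u|\le K,\qquad-\Delta u=\zeta+g,\qquad\zeta=\xi(u),\qquad|g|\le r_*^{-2}.
\]
Put $W_r=\zeta-\Pi_r[P_ru]$. Then for all $r\le r_*$,
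\begin{equation}\label{eq:apriori}
r^2\|\zeta\|_r\le Cr^{1/4},\qquad\|W_r\|_r\le Cr^{1/4}r_*^{-2}.
\end{equation}
This holds everywhere if $U$ is a torus, and at distance at least $K^{1/3}/2$ from the boundary if $U$ is a cube. The constants do not depend on $K$. On the same event, the statement also holds with $\xi$ replaced by $s\xi$, $s\in[0,1]$.
\end{lemma}

\begin{proof}
We induct on $r$. We have $W_{r_0}=0$, and the bound on $\zeta(x)$ follows from Lemma \ref{lem:pathwise} with the constant function $\phi\equiv u(x)$.

For the step from $r$ to $2r\le r_*$, we use only that $r'^2\|\zeta\|_{r'}\le1$ and $\|W_{r'}\|_{r'}\le r_*^{-2}$ for $r'\le r$. These bounds follow from \eqref{eq:apriori} if $c$ is small, so the constants will not grow with the number of steps.

Apply Lemma \ref{lem:schauder} with $\rho=Cr$ and $D=\rho K^{1/3}$. It shows that $\phi=P_{2r}u$ is locally at bounded $|\cdot|_r$-distance from a quadratic of the net. Hence $r^2\|\Pi_{2r}[\phi]\|_r\le Cr^{1/4}$ and $r^2\|W_{2r}\|_r\le C$. Thus $y=\Gamma_r(W_{2r}+g)$ satisfies $|y|_r\le C$. By \eqref{eq:kernels}, $P_ru=\phi+\Gamma_r\Pi_{2r}[\phi]+y$, and therefore
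\begin{equation}\label{eq:step}
W_{2r}-W_r=H_r\big(P_{2r}u,\Gamma_r(W_{2r}+g)\big)=:H_r.
\end{equation}
Lemma \ref{lem:pathwise} gives $\|H_r\|_r\le Cr^{-2}$, and also
\[
\|H_r\|_r\le Cr^{1/4}\big(r_*^{-2}+\|H_r\|_r\big).
\]
Iterating the second inequality nine times, on growing neighbourhoods, yields $\|H_r\|_r\le Cr^{1/4}r_*^{-2}$. Summing over scales bounds $W_{2r}=\sum_{r'\le r}H_{r'}$, and the bound on $\zeta=\Pi_{2r}[\phi]+W_{2r}$ follows. Each step loses a boundary layer of width $CrK^{1/3}$, and these widths add up to at most $K^{1/3}/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:transfer}]
Fix a countable family of smooth functions on the torus that is dense in $C^5$. By Lemma \ref{lem:limit} and Skorokhod's theorem, we can couple the two sequences of models so that, for $\phi,\psi$ in this family and all small $r$, the variables $\langle\Pi_r[\phi],\psi\rangle$ converge almost surely to the same limits.

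Let $K=AL^2+1$ and let $r_*$ be small. By \eqref{eq:good}, both events $\CG(K,r_*)$ have probability as close to one as we wish. Consider an outcome and a subsequence along which both events hold and the first model has an equilibrium $u_n$ with $|u_n|\le AL^2$. It suffices to find the required supersolution of the second model along a further subsequence.

Along such a subsequence, the Lipschitz bounds of Lemma \ref{lem:pathwise} extend the convergence from the dense family to all arguments used below. So $\Pi_r$ and $H_r$ have limits that are common to both models and obey the same bounds.

\emph{Limit of the first model.} By \eqref{eq:apriori}, $|u_n-P_ru_n|\le Cr^{1/4}+Cr^2|F|$. After extraction, $u_n\to u$ uniformly and $\xi(u_n)\to\zeta$ in distributions. The limit satisfies \eqref{eq:apriori} and \eqref{eq:step} with $g=F$. It also satisfies $u=P_*u+G_*(\zeta+F)$, where the star stands for $r_*$.

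\emph{A candidate for the second model.} On the second lattice we solve
\[
\tilde\zeta_n=s\tilde\xi(\tilde u_n),\qquad\tilde u_n=P_*u+G_*(\tilde\zeta_n+F).
\]
Then $-\Delta\tilde u_n=\tilde\zeta_n+\tilde g_n$, with $\tilde g_n=-\Delta P_*u-P_*\tilde\zeta_n$. Let $\mathcal O$ be the bounded open set of $\tilde\zeta$ with $r^2\|\tilde\zeta\|_r<r^{1/8}$ for all $r\le r_*$. On its closure, $|\tilde u_n|\le K$ and $|\tilde g_n|\le r_*^{-2}$ for large $n$. Lemma \ref{lem:apriori} therefore excludes solutions on $\partial\mathcal O$ for every $s\in[0,1]$. By Brouwer degree there is a solution in $\mathcal O$ for $s=1$. Extract limits $\tilde u,\tilde\zeta,\tilde g$ as before. The convergence of $\tilde g_n$ is uniform, and
\[
\tilde u-u=G_*(\tilde\zeta-\zeta),\qquad\tilde g-F=P_*(\zeta-\tilde\zeta).
\]

\emph{The limits agree.} Put
\[
E=\|\tilde u-u\|_\infty+r_*^2\|\tilde\zeta-\zeta\|_{r_*}\le1,\qquad T=\sup_{r\le r_*}\|\tilde W_r-W_r\|_r<\infty.
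\]
The second arguments of $H_r$ in the two versions of \eqref{eq:step} have size at most $Cr^2r_*^{-2}$, and they differ by at most $Cr^2(T+r_*^{-2}E)$. The first arguments differ by at most $CE$. So the derivative bounds of Lemma \ref{lem:pathwise} give
\[
\|\tilde H_r-H_r\|_r\le Cr^{1/4}(T+r_*^{-2}E).
\]
Since $\|W_r\|_r$ and $\|\tilde W_r\|_r$ tend to zero with $r$, summing over scales gives $T\le Cr_*^{1/4}(T+r_*^{-2}E)$. Hence $T\le Cr_*^{1/4-2}E$, and
\[
r^2\|\tilde\zeta-\zeta\|_r\le Cr^{1/4}E+r^2T\le Cr^{1/4}E.
\]
Summing again gives $E\le Cr_*^{1/4}E$, so $E=0$. Thus $\tilde g_n\to F$ uniformly, and $\tilde u_n$ is eventually a supersolution at force $F-\delta$.
\end{proof}

\subsection{Equilibria on large scales}
Fix a nonnegative $\vartheta\in C_c^\infty((-1,1)^d)$ whose integer translates sum to one, and put $\vartheta_{\ell,x}=\ell^{-d}\vartheta((\cdot-x)/\ell)$. If $|\psi|_L\le1$, $\psi$ is supported in a translate of $Q_L$ and $\ell\le L$, then
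\begin{equation}\label{eq:average}
L^{-d}\langle\zeta,\psi\rangle=(\ell/L)^d\sum_{x\in\ell\Z^d}\psi(x)\langle\zeta,\vartheta_{\ell,x}\rangle+O\big([\zeta]_\ell\,\ell/L\big).
\end{equation}
Let $\CS(\ell,A)$ be the set of $u$ that solve $\Delta u+\xi(u)=0$ on $Q_{5\ell}$ and satisfy $|u|\le A\ell^2$ on this cube and its neighbours. Define
\[
X(\ell,A)=\sup_{u\in\CS(\ell,A)}\langle\Delta u,\vartheta_{\ell,0}\rangle,\qquad
Y(\ell,A)=\sup_{u\in\CS(\ell,A)}\big([\Delta u]_\ell\text{ on }Q_\ell\big).
\]
So $X$ is the largest mean pinning force that an equilibrium can experience, and $X\le CY$.

For large $\ell$ and all $t\ge1$ we have the crude bound
\begin{equation}\label{eq:crude}
\P\big([\Delta u]_1\le t\text{ on }Q_{4\ell}\text{ for all }u\in\CS(\ell,\ell)\big)\ge1-C_p\ell^{30}t^{-p}.
\end{equation}
To see this, apply Lemma \ref{lem:apriori} and \eqref{eq:good} with $K=\ell^3$ and $r_*\asymp t^{-1/2}$. If this $r_*$ is smaller than $r_0$, then $\eps^{-d/2}\le Ct^{3/4}$. In that case a union bound for $|f_x(a)|$, over $C\ell^3t^{3/2}$ sites and $|a|\le\ell^3$, suffices.

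Given $\ell_0$ and $A_0$, define $A_k=A_0(\ell_k/\ell_0)^{1/2}$ and $\ell_{k+1}=\lceil A_k^{1/4}\ell_k\rceil$.

\begin{lemma}\label{lem:propagate}
There is $A_*$ such that the following holds for $A_0\ge A_*$, $\beta\ge20$ and $F\ge0$. Suppose that
\[
\P(X(\ell_0,A_0)>F)\le A_0^{-\beta},\qquad
\P\big(Y(\ell_k,A_k^{5/3})>A_k^{1/100}\big)\le A_k^{-2\beta}\quad\text{for all }k.
\]
Then $\P(X(\ell_k,A_k)>F+A_0^{-1/50})\le A_k^{-\beta}$ for all $k$.
\end{lemma}

\begin{proof}
Write $(\ell,A)$ and $(L,A')$ for the parameters at levels $k$ and $k+1$. Then $A'\le A^{6/5}$ and $A'L^2\le CA^{13/8}\ell^2$. Put $t=A^{1/100}$ and $\rho=A^{1/50}\ell$, and assume $\P(X(\ell,A)>F_k)\le A^{-\beta}$.

Call the points of $\ell\Z^d\cap Q_{4L}$ nodes. There are at most $A$ of them. Outside an event of probability $A^{1-2\beta}$, every $u\in\CS(L,A')$ has $[\Delta u]_\ell\le t$ on $Q_{3L}$.

Cover $Q_L$ by $C(L/\rho)^d\le A$ cubes $Q_\rho(x)$. On $Q_{2\rho}(x)$, Lemma \ref{lem:schauder} with $D=cL$ gives a harmonic quadratic $q$ with
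\[
|u-q|\le C(A^{0.05}+A^{0.935})\ell^2\le A\ell^2/2.
\]
If we relax this bound to $A\ell^2$, we can take $q$ from a deterministic set of at most $A^6$ elements. Around each node of $Q_\rho(x)$, the function $u-q$ then belongs to the translated class $\CS(\ell,A)$ for the disorder $\xi^q$.

For fixed $q$, the corresponding translates of $X(\ell,A)$ have the original law by \eqref{eq:tilt}. They are independent for nodes more than $10\ell$ apart in the maximum norm. Take a union bound over cubes, quadratics and pairs of such nodes. Outside an event of probability $A^{9-2\beta}$, for every $u$, each cube has at most $C$ nodes $x'$ with $\langle\Delta u,\vartheta_{\ell,x'}\rangle>F_k$. At every node this average is at most $Ct$ in modulus. So \eqref{eq:average} gives
\[
X(L,A')\le F_k+Ct\big((\ell/\rho)^d+\ell/L\big)\le F_k+CA^{-3/100}=:F_{k+1}.
\]
Finally, $A^{1-2\beta}+A^{9-2\beta}\le A'^{-\beta}$ and $\sum_kCA_k^{-3/100}\le A_0^{-1/50}$.
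\end{proof}

\begin{lemma}\label{lem:rough}
There is $C_0$ such that $\P(Y(L,L^{5/6})>C_0)\le L^{-20}$ for all $L\ge C_0$.
\end{lemma}

\begin{proof}
By \eqref{eq:crude}, Lemma \ref{lem:propagate} applies with $\ell_0$ large, $A_k=\ell_k^{1/2}$, $\beta=600$ and $F=CA_0^{1/100}$. It also applies to the reflected process $-f(-\cdot)$. Hence, outside an event of probability $2\ell_k^{-300}$, we have $|\langle\Delta u,\vartheta_{\ell_k,0}\rangle|\le C$ for all $u\in\CS(\ell_k,\ell_k^{1/2})$.

Given a large $L$, choose $\ell=\ell_k\in[L^{1/5},L^{1/4}]$ and use \eqref{eq:crude} at scale $L$ with $t=L^{1/100}$. Let $u\in\CS(L,L^{5/6})$ and $x\in\ell\Z^d\cap Q_{3L}$. Lemma \ref{lem:schauder} approximates $u$ on $Q_{6\ell}(x)$ by a harmonic quadratic, with error
\[
C(t\ell^2+\ell^3L^{-1/6})\le\ell^{5/2}/2.
\]
There are at most $L^3$ points $x$, and a net of $L^{27}$ quadratics suffices for each. So, outside an event of probability $L^{-20}$, all the averages $\langle\Delta u,\vartheta_{\ell,x}\rangle$ are bounded by $C$. By \eqref{eq:average}, $\|\Delta u\|_r\le C$ on $Q_L$ for $L^{1/2}\le r\le L$. The smaller scales contribute at most $Ct/L$ to $[\Delta u]_L$.
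\end{proof}

The variable $X$ also controls the torus. If $u$ solves \eqref{eq:static} on $\T_{20\ell}$, then the mean of $\langle\Delta u+F,\vartheta_{\ell,x}\rangle$ over the $20^d$ points of $\ell\Z^d$ is $F$. Adding $F|\cdot-x|^2/2d$ to $u$ near $x$ and using \eqref{eq:tilt}, we get
\begin{equation}\label{eq:torus}
\P(\CE_{20\ell}(F,A))\le20^d\,\P\big(X(\ell,400A+20|F|)\ge F\big).
\end{equation}

\subsection{Construction of supersolutions}
Let $B\subset Q$ be finite sets. A \emph{scheme} on $Q$ with active set $B$ consists of a real random variable $Z$, functions $g_z$ supported in $Q$, and numbers $K_z\ge0$. Both $g_z$ and $K_z$ are nondecreasing in $z$, and we require that for all $z$
\begin{equation}\label{eq:scheme}
\P\big(\exists w:\ |w|\le K_z\1_Q,\ \ \Delta w+\1_B\xi(w)\le g_z\text{ everywhere}\big)\ge\P(Z\le z).
\end{equation}
Its \emph{value} is $-\E\operatorname{avg}_Qg_Z$, and its \emph{size} is $K_Z+\|g_Z\|_\infty$. There are two trivial examples, both of value zero. The \emph{empty scheme} has $B=\emptyset$, $g_z=0$ and $K_z=0$. The \emph{one-site scheme} has $B=Q=\{x\}$, $g_z=z\1_Q$ and $K_z=0$, with $Z$ distributed as $\xi_x(0)$.

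\begin{lemma}\label{lem:replace}
Consider a scheme and a finite set $D\supset Q$. Let $(b_x)$ be deterministic continuous functions, constant when $x\in Q$. For a closed set $\CU$ of functions, let $\CU_z$ be the set of $u$ such that $u+w\in\CU$ whenever $|w|\le K_z\1_Q$. Then
\[
\P\big(\exists u\in\CU:\Delta u+b(u)+\1_B\xi(u)\le0\text{ on }D\big)
\ge\P\big(\exists u\in\CU_Z:\Delta u+b(u)+g_Z\le0\text{ on }D\big).
\]
\end{lemma}

\begin{proof}
The set $J$ of levels $z$ at which the problem on the right is solvable is closed downwards. So the right side equals $\sup_{z\in J}\P(Z\le z)$. Fix $z\in J$ and a solution $u$, which is deterministic. By \eqref{eq:tilt}, with probability at least $\P(Z\le z)$ there is a $w$ as in \eqref{eq:scheme} for the disorder $\xi^u$. Since $b(u+w)=b(u)$, the function $u+w$ solves the problem on the left.
\end{proof}

Put $L^\pm=L\pm\lceil L^{3/4}\rceil$.

\begin{lemma}\label{lem:glue}
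Suppose there is a scheme on $Q_\ell$ of value at least $V\ge0$ whose size has all moments, and let $\delta>0$. The following statements hold, with constants and rates that depend on the scheme only through $\ell$ and these moments.
\begin{enumerate}
\item For large $L$ and all $z\ge1$, with probability at least $1-C_p(zL)^{-p}$ there is $w$ with $|w|\le zL^{3/2}\1_{Q_{L^+}}$ and
\[
\Delta w+\1_{Q_L}\xi(w)\le\hat g_z:=(z\delta-V)\1_{Q_{L^-}}+zL^{1/8}\1_{Q_{L^+}\setminus Q_{L^-}}.
\]
\item $\P(\CE_L^+(V-\delta,C))\to1$ as $L\to\infty$.
\item $\Lambda^h\ge V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Tile $Q_L$, up to a layer of width $2\ell$, by translates of $Q_\ell$ with active sets $B_i$. We apply Lemma \ref{lem:replace} repeatedly, each time conditioning on all other variables. First use the one-site scheme at each site of $Q_L\setminus\bigcup B_i$. Then use the given scheme on each tile. This replaces $\1_{Q_L}\xi(w)$ by the height-independent force
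\[
g=\sum_ig^{(i)}_{Z_i}+\1_{Q_L\setminus\bigcup B_i}\,\xi(0),
\]
whose terms are independent. It also reduces the allowed amplitude on the $i$th tile by $K_{Z_i}$.

Take $r\asymp L^{1/2}$ and $w=G_rg$, so that $\Delta w+g=P_rg$. Both $w$ and $P_rg$ are supported in $Q_{L^+}$. By independence, $\|\langle g-\E g,\psi\rangle\|_{L^p}\le C_p\|\psi\|_2$. By \eqref{eq:kernels}, \eqref{eq:sup} and a union bound over cubes, the variables
\[
L^{1/4}\|P_r(g-\E g)\|_\infty,\qquad L^{-1}\|G_rg\|_\infty,\qquad L^{-1}\max_iK_{Z_i}
\]
are bounded in every $L^p$. The function $\E g$ is bounded, and on the tiled region it is periodic with mean at most $-V$. So $|P_r\E g|\le C$ everywhere and $P_r\E g\le-V+C/r$ on $Q_{L^-}$. Markov's inequality gives the first statement.

On the torus make the same replacements, and let $w$ be the mean zero solution of $\Delta w+g=\operatorname{avg}g$. With probability tending to one, $\operatorname{avg}g\le-V+\delta$, $|\Delta P_rw|\le C$ and $|w-P_rw|\le L^{3/2}$. Hence $|w|\le CL^2$, which proves the second statement.

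For the third, put $\phi_k=|x|^2/k+2\cdot2^{3k/2}$ and apply the first statement to $\xi^{\phi_k}$, with $L=2^k$ and $z=1$. By Borel--Cantelli, for all large $k$ there is a supersolution $u_k$ at force $V-2\delta$ on the ball $|x|\le2^{k-1}$, with $|u_k-\phi_k|\le2^{3k/2}$. It satisfies $u_k\ge2^{3k/2}$. Near the boundary of its ball we have $u_{k+1}<u_k$, because $4^k/k^2\gg2^{3k/2}$. At each $x$, take the minimum of $u_k(x)$ over all large $k$ whose ball contains $x$. This is a nonnegative supersolution on the whole lattice.
\end{proof}

Apply the second statement to the empty scheme for $-f(-\cdot)$. For each $F>0$ this gives, with probability tending to one, a subsolution on $\T_L$ bounded by $CL^2$. By \eqref{eq:tilt} we can place it just below $-AL^2$. Therefore, for $F>0$ and uniformly in $h$,
\begin{equation}\label{eq:sandwich}
\P\big(\CE^+_L(F,A)\setminus\CE_L(F,A+C)\big)\to0\qquad\text{as }L\to\infty.
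\end{equation}

\subsection{Matching the two bounds}
Given a sequence $(h_n)$, call $V$ \emph{admissible} if, for some $\ell$ and all large $n$, there is a scheme on $Q_\ell$ of value at least $V$, with sizes bounded in every $L^p$ uniformly in $n$. Let $\Lambda$ be the supremum of the admissible values. The empty scheme gives $\Lambda\ge0$. Lemma \ref{lem:glue}, \eqref{eq:sandwich}, \eqref{eq:torus} and Lemma \ref{lem:rough} together give $\Lambda\le CC_0$.

Passing to a subsequence cannot decrease $\Lambda$. Call the sequence \emph{saturated} if no subsequence has a larger $\Lambda$. Every sequence has a saturated subsequence. Indeed, choose nested subsequences, the $k$th within $1/k$ of the supremum over all subsequences of its predecessor, and take the diagonal.

\begin{lemma}\label{lem:optimal}
For a saturated sequence and all $A,\gamma>0$,
\[
\lim_{L\to\infty}\limsup_n\P_n\big(X(L,A)>\Lambda+3\gamma\big)=0.
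\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:rough} at scale $\ell=\lceil L^{0.9}\rceil$ around each point of $\ell\Z^d\cap Q_{4L}$, and take $r\asymp\ell$. With probability $1-o(1)$, uniformly in $n$, every $u\in\CS(L,A)$ satisfies $|\Delta P_ru|\le C$ and $|u-P_ru|\le C\ell^2$ on $Q_{3L}$. By the interior gradient estimate, $L^{-2}u(L\,\cdot)$ is then within $o(1)$, on $[-1,1]^d$, of a function $U$ whose supremum and Lipschitz constant are at most $C_A$. If $\langle\Delta u,\vartheta_{L,0}\rangle>\Lambda+3\gamma$, then $\int U\Delta\vartheta\ge\Lambda+2\gamma$. The functions $U$ with these properties form a compact set $\mathcal K$.

For $U\in\mathcal K$, the function $U-(\Lambda+\gamma)|x|^2/2d$ is not superharmonic. So there is a quadratic $q$ with $\Delta q\ge\Lambda+\gamma$ such that $U-q$ has a strict local minimum in $(-1,1)^d$. After adding a constant to $q$, there are $\eta>0$ and closed balls $O'\subset O\subset(-1,1)^d$ with
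\[
U-q<-2\eta\text{ on }O',\qquad U-q>2\eta\text{ on a closed neighbourhood of }\partial O.
\]
These conditions are open in $U$, so finitely many choices of $(q,\eta,O',O)$ cover $\mathcal K$.

Suppose the lemma fails. Subtract $L^2q(\cdot/L)$ from $u$ and use \eqref{eq:tilt}. We find $c>0$ such that, for arbitrarily large $L$, for one of the finitely many choices and for infinitely many $n$, the following has probability at least $c$. There is a function $v$ with $|v|\le CL^2$ and
\[
\Delta v+\xi(v)\le-\Lambda-\gamma\text{ on }LO,\qquad v\le-\eta L^2\text{ on }LO',\qquad v\ge\eta L^2\text{ near }\partial(LO).
\]

Fix $\delta>0$ and an admissible $V\ge\max(0,\Lambda-\delta)$, and then take such an $L$ large. Let $w$ be given by the first statement of Lemma \ref{lem:glue} with $z=1$. With probability at least $c/2$, both $v$ and $w$ exist. In that case replace $w$ by $\min(v,w)$ on $LO$. This does not change $w$ near $\partial(LO)$, and the result equals $v$ on $LO'$. Since $V\le\Lambda$, the new function satisfies
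\[
\Delta w+\1_{Q_L}\xi(w)\le\hat g_0:=\hat g_1-\gamma\1_{LO'}.
\]
We thus have a scheme on $Q_{L^+}$ with integer levels $z\ge0$, profiles $\hat g_z$ and $K_z=(C+z)L^2$. Its law is given by $\P(Z=0)=c/2$ and $\P(Z>z)=\inf_pC_p(zL)^{-p}$ for $z\ge1$. Its value is at least
\[
V-2\delta+c'\gamma-o(1)\qquad(L\to\infty),
\]
where $c'>0$ does not depend on $\delta$ or $L$. For small $\delta$ and large $L$ this exceeds $\Lambda$ by a fixed amount along a subsequence, which contradicts saturation.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Pass to a saturated subsequence. The second assertion follows from Lemma \ref{lem:glue} and \eqref{eq:sandwich}. The third follows from \eqref{eq:sandwich}, \eqref{eq:torus} and Lemma \ref{lem:optimal}. Lemma \ref{lem:glue} also gives $\liminf\Lambda^{h_n}\ge\Lambda$. It remains to prove the upper bound.

Let $\gamma>0$. Choose $A_0\ge A_*$ with $A_0^{1/100}\ge C_0$ and $A_0^{-1/50}\le\gamma$. Then choose $\ell_0\ge A_0^2$ large. By Lemmas \ref{lem:optimal} and \ref{lem:rough}, Lemma \ref{lem:propagate} applies with $\beta=20$ for all large $n$. It gives
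\begin{equation}\label{eq:allscales}
\P_n\big(X(\ell_k,A_k)>\Lambda+4\gamma\big)\le A_k^{-20}\qquad\text{for all }k.
\end{equation}
Fix such an $n$, so that constants may now depend on $\eps$. Put $F=\Lambda+5\gamma$, $\ell=\ell_k$ and $L=\lceil\ell^{1.1}\rceil$. The following statements hold with probability tending to one as $k\to\infty$.

We have $|\xi_x(a)|\le(L+|a|)^{0.001}$ for all $x\in Q_L$ and $a\in\R$. So every solution $u$ of \eqref{eq:static} in $Q_L$ with zero boundary values satisfies
\[
|\Delta u|\le L^{0.01},\qquad|u|\le CL^{1.01}\operatorname{dist}(\cdot,Q_L^c),\qquad|\nabla u|\le CL^{1.01}\text{ on }Q_{L/2}.
\]
Put $\bar u(x)=\langle u,\vartheta_{\ell,x}\rangle$. Since $A_k\asymp\ell^{1/2}$, we have $L^{2.01}\ll A_k\ell^2$ and $L^dA_k^{-20}\to0$. We can therefore apply \eqref{eq:allscales} around every site $x\in Q_{L-6\ell}$, after tilting by $F|\cdot-x|^2/2d$. This gives $\Delta\bar u\le-\gamma$ on that cube. On its boundary, $|\bar u|\le C\ell L^{1.01}=o(L^2)$. By the maximum principle,
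\[
u(0)=\bar u(0)+o(L^2)\ge c\gamma L^2.
\]

Since $\xi$ grows sublinearly, the Dirichlet problem has a nonpositive subsolution. So every nonnegative supersolution on the lattice lies above one of these solutions $u$. As $L$ is arbitrarily large, almost surely no such supersolution exists. Thus $\Lambda^{h_n}\le\Lambda+5\gamma$.
\end{proof}

\subsection{Positivity and conclusion}
\begin{proof}[Proof of Proposition \ref{prop:positive}]
We construct a scheme whose value is bounded below uniformly in small $\eps$. We use the standard Green function, Harnack and difference estimates for the lattice Laplacian \cite[Chapters 4 and 6]{LL}.

Let $B=Q_\rho$ and $D=Q_{N\rho}$, with $N$ large and $\eps\ll\rho$. Let $G^D$ be the Dirichlet Green operator of $D$. Put $\sigma=\rho^{d/2}$, and put $\mathsf g=\log N$ if $d=2$ and $\mathsf g=1/\rho$ if $d=3$. Then $G^D\1_B\asymp\rho^d\mathsf g$ on $B$. We fix $\rho$ by the relation $\sigma\mathsf g=\theta$, where $\theta$ is a small constant. No constant below depends on $N$.

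For $w$ vanishing outside $D$, let $S(w)=\eps^d\sum_{y\in\partial D}\Delta w(y)$, where $\partial D$ is the outer boundary. This flux is increasing in $w$, and $S(G^D\zeta)=\langle\zeta,\1_D\rangle$. Let $\chi$ be the restriction of $\Delta G^D(\cdot,0)$ to $\partial D$, which is positive, and put $Z(w)=\max_{\partial D}\Delta w/\chi$. Let $w_-\le w_+$ be the minimal and maximal solutions of
\[
\Delta w+\1_B\xi(w)=0\text{ in }D,\qquad w=0\text{ outside }D.
\]
They exist by comparison, and for fixed $\eps$ they have all moments, because $\xi$ grows sublinearly.

\emph{Step 1: comparison with the linear model.} Let $\tilde w$ have the law of $G^D(\1_B\xi(0))$. Lemma \ref{lem:replace}, with the one-site scheme at each site of $B$, shows that for closed sets $\CU$ of functions vanishing outside $D$,
\begin{equation}\label{eq:linear}
\P(\CU\text{ contains a supersolution})\ge\P(\tilde w\in\CU).
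\end{equation}
Taking decreasing sets $\CU$, we see that $w_-$ is stochastically smaller than $\tilde w$. By Strassen's theorem \cite{St} we can couple them so that $v=\tilde w-w_-\ge0$.

The function $v$ is harmonic in $D\setminus B$. By Harnack's inequality on the boundary of $Q_{2\rho}$ and the maximum principle, $v$ is comparable outside $Q_{2\rho}$ to a multiple of $G^D(\cdot,0)$. Hence $\Delta v\ge cS(v)\chi$ on $\partial D$, and so $Z(w_-)\le Z(\tilde w)-cS(v)$.

Next, $Z(\tilde w)$ has the law of $\max_y\langle\1_B\xi(0),\psi_y\rangle$, where each $\psi_y$ is positive and harmonic in $Q_{N\rho/2}$ with $\psi_y(0)=1$. Thus $|\psi_y-1|_\rho\le C/N$ on $Q_{3\rho}$, and \eqref{eq:sup} gives $\E Z(\tilde w)\le C\sigma/N$. We also have $\E S(\tilde w)=0$. Since $-f(-\cdot)$ has the law of $f$, we have $\E S(w_+)=-\E S(w_-)$. Altogether,
\begin{equation}\label{eq:hysteresis}
\E Z(w_-)\le C\sigma/N-c\,\E S(w_+-w_-).
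\end{equation}

\emph{Step 2: bistability.} The odd function $\mathsf k=-R'=\E[f'(0)f(\cdot)]$ lies in the Cameron--Martin space of $f$. Since $R$ is not constant, $\mathsf k'(0)>0$, and so $\mathsf k>0$ on some interval $(0,2a]$. Let $\varphi$ be the multiple of $G^D\1_B$ with maximum $a$. Then
\[
ca\le\varphi\le a\text{ on }B,\qquad-\Delta\varphi\le C(\theta\sigma)^{-1}\1_B\text{ in }D,\qquad S(\varphi)\ge c\sigma/\theta.
\]
For $r\asymp\rho$ and $\zeta$ supported in $B$ we have $G^D\zeta=G_r\zeta+G^DP_r\zeta$. With \eqref{eq:sup}, this gives $\E\|\tilde w\|_\infty\le C\sigma\mathsf g=C\theta$. Fix $\theta$ so that $|\tilde w|\le\varphi/2$ on $B$ with probability at least $3/4$.

By \eqref{eq:linear} applied to $\xi^{-\varphi}$, with probability at least $3/4$ there is $w$, vanishing outside $D$, with
\[
|w+\varphi|\le\varphi/2\text{ on }B,\qquad\Delta w+\1_B\xi(w)\le-\Delta\varphi\text{ in }D.
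\]
On $B$ we have $\mathsf k(w)\le-c$. So $w$ is a supersolution for the shifted disorder $\xi+C(\theta\sigma)^{-1}\1_B\mathsf k$. By symmetry, with probability at least $3/4$ the shifted disorder has a subsolution that is at least $\varphi/2$ on $B$. Hence, for the shifted disorder, $w_+-w_-\ge\varphi$ on $B$ with probability at least $1/2$.

The squared Cameron--Martin norm of the shift is at most $C(\theta\sigma)^{-2}\rho^d=C\theta^{-2}$. So the same event has probability at least $c$ for $\xi$ itself. On this event, $w_+-w_-\ge\varphi$ on all of $D$ by the maximum principle. Therefore $\E S(w_+-w_-)\ge c\sigma$.

\emph{Step 3: the scheme.} By \eqref{eq:hysteresis} we can fix $N$, and with it $\rho$, so that $\E Z(w_-)\le-c\sigma$ for all small $\eps$. Fix $\ell$ with $D\cup\partial D\subset Q_\ell$, and set
\[
Z=\max\big(Z(w_-),\|w_-\|_\infty-T\big),\qquad g_z=z\chi,\qquad K_z=(z+T)_+.
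\]
The function $w_-$ shows that this is a scheme. For $T=T(h)$ large, its value is at least $c\sigma\ell^{-d}$. Its size depends on $h$ but has all moments. The third statement of Lemma \ref{lem:glue}, applied for each $h$ separately, gives $\Lambda^h\ge c\sigma\ell^{-d}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f$ and $\tilde f$ have covariance $R$, and let $h_n,\tilde h_n\to0$. Pass to subsequences as in Proposition \ref{prop:sharp}, with limits $\Lambda$ and $\tilde\Lambda$. Suppose $\tilde\Lambda<\Lambda$, and choose $\tilde\Lambda<F-\delta<F<\Lambda$. For a suitable $A$ and large $L$,
\[
\liminf_n\P_n(\CE_L(F,A))>\tfrac34,\qquad\limsup_n\tilde\P_n(\CE_L^+(F-\delta,A+1))<\tfrac14.
\]
This contradicts Proposition \ref{prop:transfer}. By symmetry, $\Lambda=\tilde\Lambda$. So $\Lambda^h$ converges to a finite limit that depends only on $R$. If $R$ is not constant, the limit is positive by Proposition \ref{prop:positive}. Finally, $\eps^2\sim h^{4/(4-d)}$.
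\end{proof}

\appendix
\section{Technical lemmas on kernels and effective forces}\label{app}
We use a polynomial finite range decomposition, as in \cite{Ba}. For $\lambda\in[0,4d/\eps^2]$, define $\theta\in[0,\pi/2]$ by $\sin^2\theta=\eps^2\lambda/4d$. With $m=\lceil r/\eps\rceil$, set
\[
p_r(\lambda)=\Big(\frac{\sin m\theta}{m\sin\theta}\Big)^{20},\qquad
P_r=p_r(-\Delta),\qquad\Gamma_r=\frac{p_r-p_{2r}}{\lambda}(-\Delta).
\]
The function $p_r$ is a polynomial of degree $10(m-1)$ in $\lambda$. It satisfies $0\le p_r\le C(1+r^2\lambda)^{-10}$ and $|1-p_r|\le Cr^2\lambda$. So the kernels have range $Cr$, and Fourier inversion gives $|\nabla^jP_r|\le Cr^{-d-j}$ and $|\nabla^j\Gamma_r|\le Cr^{2-d-j}$ for $j\le16$. This proves \eqref{eq:kernels}. For fixed $r$, these kernels and their differences converge uniformly as $\eps\to0$, by dominated convergence of the symbols.

\begin{lemma}\label{lem:schauder}
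Let $r\le\rho\le D$, and suppose $|u|\le K$ and $\|\Delta u\|_r\le t$ on $Q_{CD}(x)$. Then there is a harmonic quadratic $q$ with
\[
|P_ru-q|_r\le C\big(t\rho^2+K(\rho/D)^3\big)\quad\text{on }Q_\rho(x).
\]
If also $[\Delta u]_r\le t$, the same bound holds for $|u-q|$.
\end{lemma}

\begin{proof}
We may take $\rho$ and $D$ to be powers of two. By \eqref{eq:kernels}, $|P_ru-P_\rho u|_r\le Ct\rho^2$ and $|u-P_ru|\le Cr^2[\Delta u]_r$. From $P_\rho u=P_Du-\sum_{\rho\le r'<D}\Gamma_{r'}\Delta u$ we get
\[
|\nabla^jP_\rho u|\le C(t\rho^{2-j}+KD^{-j}),\qquad j=3,4.
\]
So the second order Newton polynomial of $P_\rho u$ at $x$ has the required accuracy. Since $|\Delta P_\rho u|\le Ct$, subtracting a multiple of $|\cdot-x|^2$ makes it harmonic and preserves the bound.
\end{proof}

We also write $\Pi_r^k(b_1,\dots,b_k)$ for the symmetric multilinear form of $\Pi_r^k$. Its value at $x$ involves only sites within distance $C_kr$ of $x$. Call $b$ \emph{elementary} if $b_x=v(x)\xi_x^{(j)}(\cdot+a)$, with $v$ deterministic and $|v|\le1$. The next lemmas hold on the lattice, and on $\T_L$ for small $r$.

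\begin{lemma}\label{lem:moments}
For elementary $b_1,\dots,b_k$ and $p\ge2$,
\[
\|\langle\Pi_r^k(b_1,\dots,b_k),\psi\rangle\|_{L^p}\le C\mu_r^{k-1}\|\psi\|_2,\qquad\mu_r=\sum_{r'<r}r'^\alpha,
\]
where $C$ depends on $k$, $p$ and the orders $j$, but not on the shifts $a$ or on $r$. If each $\Gamma_{r'}$ is replaced by $s_{r'}\Gamma_{r'}$ with $s_{r'}\in\R$, the bound holds with $\mu_r=\sum_{r'<r}|s_{r'}|r'^\alpha$.
\end{lemma}

\begin{proof}
By polarization, it suffices to bound $\Pi_r^k(b)$ when $b$ is a signed sum of $k$ elementary fields. The $b_x$ are then independent centred stationary processes.

We first show that $\E\Pi_r^k(b)(x)=0$. This cancellation is familiar from dimensional reduction \cite{PS}. Regard $\zeta(x)=z$ as a variable and solve the formal equations at all other sites. This gives $(G_r\zeta)(x)=U(z)$, where the formal series $U$ does not involve $b_x$. Lagrange inversion of the remaining equation $z=b_x(U(z))$ yields
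\[
\zeta(x)=\sum_{m\ge1}\frac1{m!}\,\partial_z^{m-1}\big[b_x(U(z))^m\big]_{z=0}.
\]
By stationarity, $\E\,b_x(a)^m$ does not depend on $a$. So averaging over $b_x$ kills the terms with $m\ge2$, in each degree. The term $m=1$ has mean zero because $b_x$ is centred.

Now induct on $k$. The case $k=1$ is the Marcinkiewicz--Zygmund inequality. Write $\Pi_r=\sum_k\Pi^k_r$ for the full formal series. Uniqueness of the formal solution gives
\begin{equation}\label{eq:flow}
\Pi_{2r}(b)=\Pi_r(b^v),\qquad v=s_r\Gamma_r\Pi_{2r}(b),\qquad b^v=\sum_jv^jb^{(j)}/j!.
\end{equation}
Hence $\Pi_{2r}^k(b)-\Pi_r^k(b)$ is a finite combination of terms $\Pi_r^m(v_1b^{(j_1)},\dots,v_mb^{(j_m)})$ with $m<k$. Each $v_i$ is a product of $j_i$ factors $s_r\Gamma_r\Pi_{2r}^{k'}(b)$, and the degrees $k'$ of all these factors add up to $k-m$.

By induction, at any point, such a factor and its scaled differences $r^j\nabla^j$, $j\le4$, have $L^p$ norm at most $C|s_r|r^\alpha\mu_{2r}^{k'-1}$. Let $Q$ be a cube of side $r$ and expand each $v_i$ near $Q$ by \eqref{eq:fourier}. H\"older's inequality and the induction hypothesis give
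\[
\|\langle\Pi_{2r}^k(b)-\Pi_r^k(b),\1_Q\psi\rangle\|_{L^p}\le C|s_r|r^\alpha\mu_{2r}^{k-2}\|\1_Q\psi\|_2.
\]
As $Q$ runs through a partition, these variables are centred and split into boundedly many independent families. By the Marcinkiewicz--Zygmund inequality, the same bound holds without $\1_Q$. Sum over scales, using $\Pi_{r_0}^k=0$ for $k\ge2$.
\end{proof}

\begin{lemma}\label{lem:pathwise}
There are random variables $\Xi_{r,x}(\xi)$, with all moments bounded uniformly in $r,x,h$, such that the following holds. Let $\lambda=r^{1/4}\le1$ and $\Xi_{r,x}\le\lambda^{-1}$, and let $|\phi|_r,|y|_r\le M$ on $Q_{Cr}(x)$. Then on $Q_r(x)$
\[
r^2\|\Pi_r[\phi]\|_r+r^2\|\Pi_{2r}[\phi]\|_r\le C_M\lambda,\qquad
r^2\|H_r(\phi,y)\|_r\le C_M(\lambda^9+\lambda|y|_r).
\]
The derivatives with respect to $\phi$, in a direction of unit $|\cdot|_r$-norm, obey the same bounds. The derivative of $r^2H_r$ with respect to $y$ in such a direction has $\|\cdot\|_r$-norm at most $C_M\lambda$. On the same event, these bounds also hold for $s\xi$, $s\in[0,1]$.
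\end{lemma}

\begin{proof}
Let $\hat\xi=(1-\partial^2)^4\xi$, and let $J$ be the decaying fundamental solution of $(1-\partial^2)^4$ on $\R$. It is $C^6$, and its derivatives are bounded by $Ce^{-|a|/2}$. For any functions $v$ and $\phi$,
\[
v(x)\,\xi_x^{(j)}(\cdot+\phi(x))=\int v(x)J(\phi(x)-a)\,\hat\xi^{(j)}_x(\cdot+a)\,da,
\]
and $|vJ(\phi-a)|_r\le C_Me^{-|a|/2}|v|_r$ if $|\phi|_r\le M$. Expand these multipliers and the test function by \eqref{eq:fourier} near a cube $Q=Q_{Cr}(x)$. Define
\[
\Xi_{r,x}=\sum\omega_{\nu_0}\cdots\omega_{\nu_k}\,r^{2-d-\alpha k}\int e^{-\sum|a_i|/2}
\Big|\Big\langle\Pi^k_{r'}\big((e_{\nu_i}\hat\xi^{(j_i)}(\cdot+a_i))_{i\le k}\big),\1_Qe_{\nu_0}\Big\rangle\Big|\,da,
\]
where the sum is over $r'\in\{r,2r\}$, $k\le8$, $j_i\le10$ and all $\nu_i$. Its moments are bounded by Lemma \ref{lem:moments}. If $|\phi_i|_r\le M$, multilinearity and $\alpha\ge1/2$ give
\begin{equation}\label{eq:multilinear}
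r^2\big\|\Pi^k_{r'}\big((v_i\,\partial^{j_i}\xi^{\phi_i})_{i\le k}\big)\big\|_r\le C_M\Xi_{r,x}r^{\alpha k}\prod_i|v_i|_r\le C_M\lambda^k\prod_i|v_i|_r.
\end{equation}
This bounds $\Pi_r[\phi]$, $\Pi_{2r}[\phi]$ and their first two derivatives. It therefore also bounds $H_r(\phi,y)-H_r(\phi,0)$ and its derivatives as required.

Finally, consider $H_r(\phi,0)$ for the disorder $s\xi$ as a function of $s$. By \eqref{eq:flow}, its derivatives of order at most eight vanish at $s=0$. Each term of its ninth derivative has total degree at least nine in $\xi$. By \eqref{eq:multilinear} and \eqref{eq:kernels}, each such term is bounded by $C_M\lambda^9r^{-2}$. The same is true after one derivative in $\phi$. Taylor's formula completes the proof.
\end{proof}

\begin{lemma}\label{lem:limit}
Fix $L$. As $h\to0$, the variables $\langle\Pi_r[\phi],\psi\rangle$ on $\T_L$, indexed by small $r$ and smooth deterministic $\phi,\psi$, converge in finite-dimensional distributions. The limit depends only on $R$.
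\end{lemma}

\begin{proof}
Fix a power of two $\rho<r$. In Lemma \ref{lem:moments} take $s_{r'}=s$ for $r'<\rho$, and $s_{r'}=1$ otherwise. Then $\langle\Pi_r^k(\xi^\phi),\psi\rangle$ is a polynomial in $s$ of degree less than $k$. By that lemma and \eqref{eq:tilt}, it is bounded in $L^2$ for $|s|\le\rho^{-\alpha}$. So its values at $s=0$ and $s=1$ differ by $O(\rho^\alpha)$ in $L^2$, uniformly in $h$. It thus suffices to prove convergence at $s=0$ for each fixed $\rho$.

At $s=0$, the variable is a finite sum over trees. The edges carry the kernel $G_r-G_\rho$, which converges together with its differences up to order sixteen. The vertices carry the fields $\eps^d\sum_x\xi_x^{(j)}(\phi(x))\delta_x$. Each tree is a continuous multilinear function of these fields in $H^{-2}$.

The fields are bounded in $L^2(\Omega;H^{-7/4})$, so they are tight in $H^{-2}$. By the central limit theorem, they converge jointly to centred Gaussian fields, whose covariances are given by derivatives of $R$.
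\end{proof}

\end{document}
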